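\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\Orth}{\mathop{\null\mathrm {O}}\nolimits}
\newcommand{\Ot}{\widetilde{\Orth}}
\newcommand{\age}{\mathop{\mathrm {age}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm {Im}}\nolimits}
\newcommand{\latt}[1]{{\langle{#1}\rangle}}
\newcommand{\hpsi}{\widehat{\psi}}

\begin{document}
\title[Theta-series and moduli of symplectic manifolds]
{Theta-series and moduli spaces of O'Grady sixfolds and generalised Kummer varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
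We prove that the moduli space of symplectic manifolds of type OG6 with a
polarisation of degree $2d$ and divisibility $\delta$ is of general type if
$d\geqslant 3200\,\delta^2$. We also give explicit bounds for generalised Kummer
varieties of every dimension and divisibility. The proof uses a singular metric
on the canonical bundle defined by a theta-series.
\end{abstract}
\maketitle

\section{Introduction}

A component of the moduli space of polarised irreducible symplectic manifolds is
an open subset of a modular variety $\Gamma\backslash\cD(L)$, where $L$ is a
lattice of signature $(2,n)$. Such varieties are usually shown to be of general
type by means of a cusp form of weight less than $n$ vanishing on the
ramification divisor. This was done for K3 surfaces in \cite{GHS1}, and for the
deformation types $\mathrm{K3}^{[m]}$ and OG10 in \cite{GHS2}, \cite{GHS3} and
\cite{BBBF}. The cusp forms in these papers are quasi-pullbacks of the Borcherds
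form $\Phi_{12}$.

For the two other known deformation types, the generalised Kummer varieties and
the O'Grady sixfolds (OG6), we have $n=4$ and $n=5$. Here the weight of a
quasi-pullback is too large. Moreover the theorem on canonical singularities of
\cite{GHS1} and the finiteness theorems of Ma \cite{Ma} require $n\geqslant 9$.
Dawes \cite{Da} studied generalised Kummer fourfolds with a split polarisation
and obtained general type results which are conditional on the existence of
cusp forms of low weight. Some moduli spaces of both types and of small degree
are uniruled (see \cite{BBFW}). We do not know of any moduli space of type OG6
that has been shown in the literature to be of general type.

In this paper we give unconditional and explicit bounds for both types. Let the
polarisation be primitive, of degree $2d$ and divisibility $\delta$. We prove
that every component of the moduli space is of general type in the following
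cases (see Theorems \ref{thm-OG} and \ref{thm-Kum}):
$$
\begin{array}{lll}
\text{OG6}, & \delta=1,2, & d\geqslant 3200\,\delta^2;\\[1mm]
\text{Kummer type, dimension } 2m, & \delta\geqslant 3, & d(m+1)\geqslant 175\,\delta^2;\\[1mm]
\text{Kummer type, dimension } 2m, & \delta=1,2, & d(m+1)\geqslant 10^5\,\delta^2.
\end{array}
$$
Only finitely many lattices $L$ are not covered. We do not determine the Kodaira
dimension for them, and we do not expect the bounds to be optimal.

In \S 2 we construct a function $G$ on $\cD(L)$ which replaces the cusp form.
Its terms are the Green functions of Kudla \cite{Ku}, and their curvatures add
up to theta-series of Kudla and Millson \cite{KM}. We combine two such series,
taken at $\tau=iy$ and $\tau=i/y$, so that they cancel. Then $e^{-G/2}$ behaves
like the squared norm of a Borcherds product \cite{Bo} of small weight with
infinitely many divisors. The positivity of a function together with its Fourier
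transform is used as in the method of Cohn and Elkies \cite{CE}.

In \S 3 we prove a numerical criterion for general type (Theorem \ref{thm-crit}).
The one function $G$ takes care of the ramification divisor, the cusps and the
non-canonical singular points. The count of eigenvalues in the proof is that of
the Reid--Tai criterion (see \cite{Ta} and \cite{GHS1}). For other uses of
singular metrics on quotients of bounded domains see \cite{CDG}.
In \S 4 we apply the criterion to the moduli spaces.

\section{Theta-series and Green functions}

Let $L$ be an even lattice of signature $(2,n)$ with $n\geqslant 4$. We denote its
dual lattice by $L^\vee$ and we put
$$
A=L^\vee/L,\qquad D=|A|,\qquad k=1+\tfrac n2 .
$$
Let $\check\cD(L)\subset \PP(L\otimes\CC)$ be the quadric $(Z,Z)=0$ and let
$\cD(L)$ be one of the two components of its open subset $(Z,\overline Z)>0$.
The group $\Orth^+(L)$ is the stabiliser of $\cD(L)$ in $\Orth(L)$, and $\Ot(L)$ is
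the kernel of the action of $\Orth(L)$ on $A$. We write $dd^c=i\partial\bar\partial$.
The form $\omega=-dd^c\log (Z,\overline Z)$ is an invariant K\"ahler form on $\cD(L)$.

For $[Z]\in\cD(L)$ and $\lambda\in L\otimes\RR$ we put
$$
R(\lambda)=R_Z(\lambda)=\frac{2|(\lambda,Z)|^2}{(Z,\overline Z)},\qquad
P(\lambda)=R(\lambda)-(\lambda,\lambda).
$$
Then $R(\lambda)$ and $-P(\lambda)$ are the norms of the projections of $\lambda$
to the positive plane defined by $Z$ and to its orthogonal complement. In
particular $P+R$ is positive definite.

For an even real function $\psi$ on $A$ let
$\hpsi(\lambda)=\sum_{\gamma\in A}\psi(\gamma)e^{2\pi i(\gamma,\lambda)}$.
We consider $\psi$ and $\hpsi$ also as functions on $L^\vee$. The Poisson formula
for a Schwartz function $f$ on $L\otimes\RR$ reads
\begin{equation}\label{poisson}
\sum_{\lambda\in L^\vee}\psi(\lambda)f(\lambda)=
D^{-1/2}\sum_{\lambda\in L^\vee}\hpsi(\lambda)\widehat f(\lambda),
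\end{equation}
where $\widehat f$ is the self-dual Fourier transform with respect to $(\cdot,\cdot)$.
Poisson summation also gives, for any positive definite real matrix $S$ of size $\rho$,
\begin{equation}\label{gauss}
\sum_{x\in\ZZ^\rho}e^{-\pi\,{}^txSx}\geqslant (\det S)^{-1/2}.
\end{equation}
We shall use the exponential integral $E_1(u)=\int_1^\infty e^{-ut}\,dt/t$.
The function $E_1(u)+\log u$ is entire, and for $u>0$ we have
\begin{equation}\label{E1}
E_1(u)\geqslant -\log u-1,\qquad 0<e^uE_1(u)\leqslant\log(1+u^{-1}).
\end{equation}

\begin{definition}
An even function $\psi:A\to\RR$ is called {\bf admissible} if $\psi\geqslant0$ and
$\hpsi\geqslant 0$. For an admissible $\psi$ and $y>0$ we put
$B=y^kD^{-1/2}$, $b=\min\hpsi$ and
$$
G(Z)=\sum_{0\ne\lambda\in L^\vee}\Bigl(
\psi(\lambda)\,e^{\pi(\lambda,\lambda)/y}E_1\bigl(2\pi R_Z(\lambda)/y\bigr)
+B\,\hpsi(\lambda)\,e^{\pi y(\lambda,\lambda)}E_1\bigl(2\pi yR_Z(\lambda)\bigr)\Bigr).
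$$
\end{definition}

All terms take values in $[0,+\infty]$. The function $G$ is invariant under the
stabiliser of $\psi$ in $\Orth^+(L)$. The coefficient of $-\log R(\lambda)$ in the
term of index $\lambda$ is
$$
\mu(\lambda)=\psi(\lambda)\,e^{\pi(\lambda,\lambda)/y}+B\,\hpsi(\lambda)\,e^{\pi y(\lambda,\lambda)}.
$$

\begin{proposition}\label{pr-curv}
The series $G$ converges in $L^1_{\rm loc}$. Locally $-G$ is the sum of a
plurisubharmonic function and a smooth function, and in the sense of currents
$$
dd^cG\leqslant \bigl(\psi(0)+B\,\hpsi(0)\bigr)\,\omega .
$$
\end{proposition}

\begin{proof}
Fix a Euclidean norm $|\cdot|$ on $L\otimes\RR$ and a compact subset of $\cD(L)$.
By \eqref{E1} the term of index $\lambda$ is at most
$C\,e^{-c_0|\lambda|^2}\log(1+C/R(\lambda))$ on this subset, for some $C,c_0>0$.
The functions $\log R_Z(\lambda)$ with $|\lambda|=1$ are bounded in $L^1_{\rm loc}$,
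because the non-zero holomorphic functions $(\lambda,Z)$ form a compact family.
Since $R$ is homogeneous in $\lambda$, the series converges in $L^1_{\rm loc}$.

Let $(Z_0,\overline Z_0)=2$. A tangent vector at $[Z_0]$ is given by a vector
$v\in L\otimes\CC$ orthogonal to $Z_0$ and $\overline Z_0$. We put
$\|v\|^2=-(v,\overline v)$ and calculate the Levi forms along the curve
$Z=Z_0+\zeta v-\frac14\zeta^2(v,v)\overline Z_0$ at $\zeta=0$. The value of $\omega$
is $\frac12\|v\|^2$. Outside the divisor $(\lambda,Z)=0$ we have
$dd^c\log R(\lambda)=\omega$ and
$R(\lambda)\,|\partial_\zeta\log R(\lambda)|^2=|(\lambda,v)|^2$. Therefore for $s>0$
the Levi form of $E_1(sR(\lambda))$ is
\begin{equation}\label{levi}
e^{-sR(\lambda)}\bigl(s\,|(\lambda,v)|^2-\tfrac12\|v\|^2\bigr).
\end{equation}
The function $E_1(sR(\lambda))+\log|(\lambda,Z)|^2$ is smooth. Hence on the whole of
$\cD(L)$ the current $dd^cE_1(sR(\lambda))$ is at most the smooth form \eqref{levi}.
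We put
$$
f_y(\lambda)=\bigl(2\pi y\,|(\lambda,v)|^2-\tfrac12\|v\|^2\bigr)\,
e^{-\pi y(P(\lambda)+R(\lambda))}.
$$
The sum of the smooth forms corresponding to the terms of $G$ converges locally
uniformly, and its value on $v$ is
\begin{equation}\label{levi-sum}
\sum_{\lambda\ne0}\bigl(\psi(\lambda)f_{1/y}(\lambda)+B\,\hpsi(\lambda)f_y(\lambda)\bigr).
\end{equation}
In one variable the Fourier transform of $2\pi y^{-1}x^2e^{-\pi x^2/y}$ is
$y^{1/2}(1-2\pi yx^2)e^{-\pi yx^2}$. Applying this to the real and imaginary parts of
$v$ we get $\widehat{f_{1/y}}=-y^kf_y$. By \eqref{poisson} the sum \eqref{levi-sum}
becomes zero if we add the term with $\lambda=0$. Thus \eqref{levi-sum} is equal to
$\frac12\|v\|^2(\psi(0)+B\hpsi(0))$. The partial sums of $-G$ decrease, so both
remaining claims follow by passing to the limit.
\end{proof}

\noindent
{\bf Remark.} The following check of the constant is not used below. Let
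$L=II_{2,26}$, $\psi=1$ and $y=1$. Then $\mu(\lambda)=2e^{-2\pi j}$ for
$(\lambda,\lambda)=-2j$. A formal Borcherds product with these multiplicities has
weight $24\sum_j\sigma_{13}(j)e^{-2\pi j}$. This is equal to
$1=\frac12(\psi(0)+B\hpsi(0))$ because the Eisenstein series of weight $14$
vanishes at $i$.
\smallskip

To estimate $G$ near the cusps we express it through the theta-series
$$
\Theta(x,Z)=\sum_{\lambda\in L^\vee}\psi(\lambda)\,
e^{-\pi(P(\lambda)+xR(\lambda))/y},\qquad x>0 .
$$

\begin{lemma}\label{lem-theta}
We have
$$
G(Z)=\int_1^\infty\bigl(\Theta(x,Z)-\psi(0)\bigr)\frac{dx}{1+x}
+\int_0^1\Bigl(\Theta(x,Z)-\frac{B\,\hpsi(0)}{x}\Bigr)\frac{dx}{1+x},
$$
and both integrands are non-negative.
\end{lemma}

\begin{proof}
For any $s>0$
$$
e^{\pi s(\lambda,\lambda)}E_1(2\pi sR(\lambda))=
\int_1^\infty e^{-\pi s(P(\lambda)+xR(\lambda))}\frac{dx}{1+x}.
$$
Taking $s=1/y$ we get the first integral. For $s=y$ we substitute $1/x$ for $x$
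and use the identity
$$
\Theta(x,Z)=\frac Bx\sum_{\lambda\in L^\vee}\hpsi(\lambda)\,
e^{-\pi y(P(\lambda)+R(\lambda)/x)},
$$
which is a particular case of \eqref{poisson}.
\end{proof}

Let $r\in L$ be a primitive vector with $(r,r)=-2p<0$ such that the reflection
$\sigma_r(x)=x+p^{-1}(x,r)r$ belongs to $\Orth(L)$. We define the
{\it multiplicity} of $G$ along its mirror by
$$
M(r)=\sum_{\lambda\in L^\vee\cap\,\QQ_{>0}r}\mu(\lambda).
$$

\begin{lemma}\label{lem-mirror}
The group $(\sigma_r-1)A$ is cyclic of order $p$ and is generated by $r/p\in L^\vee$.
If $\psi\geqslant\beta\geqslant 0$ on this group, then
$$
M(r)\geqslant\frac\beta2\Bigl(\sqrt{\frac{yp}2}-1\Bigr)
\qquad\text{and}\qquad
M(r)\geqslant\frac{bB}2\Bigl(\sqrt{\frac{p}{2y}}-1\Bigr).
$$
\end{lemma}

\begin{proof}
Since $r$ is primitive, $(L^\vee,r)=\ZZ$ and $(\sigma_r-1)L^\vee=\ZZ\,r/p$.
The vector $jr/p$ has norm $-2j^2/p$. We apply \eqref{gauss} with $\rho=1$ to each
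of the two parts of $\sum_{j\geqslant1}\mu(jr/p)$.
\end{proof}

\section{A criterion for general type}

Let $\ell\in L$ be primitive and isotropic, and let $\kappa\in L\otimes\QQ$ be
orthogonal and not proportional to $\ell$. The operator
$N_{\ell,\kappa}(x)=(x,\ell)\kappa-(x,\kappa)\ell$ depends only on $\kappa$ modulo
$\QQ\ell$, and its cube is zero. Its exponential
\begin{equation}\label{transv}
x\mapsto x+(x,\ell)\kappa-\bigl((x,\kappa)+\tfrac12(\kappa,\kappa)(x,\ell)\bigr)\ell
\end{equation}
is called a {\it transvection}. It belongs to $\Ot(L)$ if and only if
$\kappa\in L+\QQ\ell$. (For the necessity take $x\in L^\vee$ with $(x,\ell)=1$.)

\begin{theorem}\label{thm-crit}
Let $\Gamma<\Orth^+(L)$ be a subgroup of finite index such that $g^2\in\Ot(L)$ for all
$g\in\Gamma$. We put $c=1$ if all transvections in $\pm\Gamma$ belong to $\Ot(L)$,
and $c=2$ otherwise. Suppose that there are $y\geqslant\sqrt3$ and a
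$\Gamma$-invariant admissible function $\psi$ such that
\begin{itemize}
\item[(i)] $\psi(0)+B\,\hpsi(0)<2n$;
\item[(ii)] $y\,\psi(0)\geqslant 4\pi c$;
\item[(iii)] $M(r)\geqslant1$ for all reflections $\sigma_r\in\pm\Gamma$ with $(r,r)<0$;
\item[(iv)] $b\,(y/\sqrt3-B)\geqslant 12-2n$, if $n\leqslant 5$.
\end{itemize}
Then $\Gamma\backslash\cD(L)$ is of general type.
\end{theorem}

\begin{proof}
{\bf Reduction to a local estimate.}
Let $X^\circ$ be a non-empty Zariski open subset of $\Gamma\backslash\cD(L)$ over
which $\pm\Gamma/\{\pm1\}$ acts freely. Let $X$ be a smooth projective
compactification of $X^\circ$ such that $X\setminus X^\circ$ is a divisor.
The canonical bundle of $\check\cD(L)$ is $\mathcal O(-n)$. Hence a local section $Z$
of the affine cone defines a holomorphic $n$-form $\eta$, and this construction
is equivariant for the connected complex orthogonal group. The invariant volume
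form on $\cD(L)$ is $\Omega=|\eta|^2/(Z,\overline Z)^n$.

On a coordinate chart of $X$ with Euclidean volume form $dV$ we put
$$
u=\log\bigl(e^{-G/2}\,\Omega/dV\bigr).
$$
These functions are the weights of a singular metric on $K_X$ over $X^\circ$. By
Proposition \ref{pr-curv} and (i) they are plurisubharmonic, and
$dd^cu\geqslant\varepsilon_0\,\omega$ with $\varepsilon_0>0$. Suppose that they extend
to plurisubharmonic functions on $X$. Then $c_1(K_X)$ contains a closed positive
current whose absolutely continuous part has positive top self-intersection.
By Boucksom's theorem \cite[Theorem 1.2]{Bou} a line bundle with this property
is big, which is our claim.

Plurisubharmonic functions extend across analytic sets of codimension $2$. Thus it
suffices to consider a smooth point of $X\setminus X^\circ$, with coordinates
$(q,w)\in\CC\times\CC^{n-1}$ in which this divisor is $q=0$. We shall prove that on a
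small fixed polydisc
\begin{equation}\label{goal}
e^{-G/2}\,\Omega\leqslant C_\varepsilon|q|^{-\varepsilon}dV
\qquad\text{for every }\varepsilon>0 .
\end{equation}
Then $u+\varepsilon\log|q|$ extends. Applying the maximum principle in $q$ and letting
$\varepsilon\to0$, we see that $u$ is locally bounded above. Therefore it extends too.
\smallskip

{\bf The local monodromy.}
Let $q=e^{2\pi it}$. The inclusion of the punctured polydisc in $X^\circ$ lifts to a
map $[Z(t,w)]$ with values in $\cD(L)$, and $[Z(t+1,w)]=[gZ(t,w)]$ for some
$g\in\pm\Gamma$ whose sign we are free to choose. This is the period map of a
polarised variation of Hodge structure with Hodge numbers $(1,n,1)$. We use the
following consequences of the monodromy theorem, the nilpotent orbit theorem and
the existence of the limit mixed Hodge structure (see \cite{Sch}).

We have $g=g_s\exp N$, where $g_s$ has finite order $f$ and commutes with the rational
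nilpotent operator $N$. We can write $Z(t,w)=\exp(tN)W$, where $W$ is a non-zero
isotropic vector which is holomorphic in $(q^{1/f},w)$ near the origin. Let $W_0$ be
its value at the origin. The point $[W_0]$ is fixed by $g_s$, and
$[\exp(tN)W_0]\in\cD(L)$ for large $\Im t$. Finally, $N$ is zero or has rank $2$,
since $h^{2,0}=1$.

Let $N\ne0$. The image of a nilpotent skew operator of rank $2$ is a degenerate plane.
Hence for any integer $j\geqslant1$ we can write $jN=N_{\ell,\kappa}$. A point of
$\cD(L)$ is never orthogonal to a non-zero real isotropic vector. Therefore
$(W_0,\ell)\ne0$, and we can normalise $W$ by $(W,\ell)=1$. With $T=\Im t/j$ we obtain
from \eqref{transv}
\begin{equation}\label{asympt}
\begin{gathered}
(Z,\ell)=1,\qquad \Im(Z,\kappa)=\Im(W,\kappa)+T(\kappa,\kappa),\\
(Z,\overline Z)=(W,\overline W)+4T\Im(W,\kappa)+2T^2(\kappa,\kappa).
\end{gathered}
\end{equation}
The same formulae hold for $W_0$ and $\exp(tN)W_0$. They show that either
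$(\kappa,\kappa)>0$, or $(\kappa,\kappa)=0$ and $\Im(W_0,\kappa)\geqslant 0$. In the
second case the inequality is strict, because otherwise $\kappa-(W_0,\kappa)\ell$
would be a real isotropic vector orthogonal to $\exp(tN)W_0$. In particular
$(Z,\overline Z)$ is bounded below by a positive constant near $q=0$. This is also
true if $N=0$.
\smallskip

{\bf The volume form.}
Let $g_sW_0=\alpha W_0$. We choose the sign of $g$ so that
$\alpha=e^{-2\pi i\theta}$ with $0\leqslant\theta<\frac12$. Let $z_1,\dots,z_n$ be
coordinates on $\check\cD(L)$ at $[W_0]$ such that $z_i\circ g_s=e^{2\pi ia_i}z_i$ with
$0\leqslant a_i<1$. We put $\age(g)=a_1+\dots+a_n$.

By the equivariance of $\eta$ under $\exp(tN)$, its pullback is a bounded multiple of
$J\,dt\wedge dw_1\wedge\dots\wedge dw_{n-1}$, where $J$ is the determinant with the rows
$$
\bigl((Nz_i)(W)+\partial_tz_i(W),\ \partial_{w_1}z_i(W),\dots,\partial_{w_{n-1}}z_i(W)\bigr).
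$$
Here $N$ is considered as a $g_s$-invariant vector field. The entries of the $i$-th row
are holomorphic in $(q^{1/f},w)$, and $t\mapsto t+1$ multiplies them by $e^{2\pi ia_i}$.
Hence they are $O(|q|^{a_i})$, and
\begin{equation}\label{vol}
\Omega\leqslant C\,|q|^{2\age(g)-2}\,dV .
\end{equation}
We say that {\it $G$ has order at least $\nu$} if $e^{-G/2}=O(|q|^{2\nu-\varepsilon})$
for every $\varepsilon>0$. By \eqref{vol}, for \eqref{goal} it is enough that $G$ has
order at least $1-\age(g)$. Since $G\geqslant0$, we may assume that $\age(g)<1$.
\smallskip

{\bf Elements of age less than $1$.}
The numbers $e^{2\pi ia_i}$ are the products of $e^{2\pi i\theta}$ with the eigenvalues
of $g_s$ on $W_0^\perp/\CC W_0$. These eigenvalues are obtained from those on
$L\otimes\CC$ by removing $\alpha$ and $\alpha^{-1}$. An eigenvalue $1$ contributes
$\theta$ to the age, and an eigenvalue $-1$ contributes $\theta+\frac12$. A pair
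$e^{\pm2\pi i\varphi}$ with $0<\varphi<\frac12$ contributes $2\theta$ if
$\varphi\leqslant\theta$ and $2\theta+1$ otherwise.

If $\theta=0$, it follows that $g_s$ is the identity or a reflection. Let $\theta>0$.
Then $\theta<\frac1n\leqslant\frac14$, and all non-real eigenvalues of $g_s$ have
$\varphi<\frac14$. For $l\geqslant3$, $l\ne6$, there is a primitive $l$-th root of unity
with $\frac14\leqslant\varphi<\frac12$. Indeed, one can take $l\varphi=\frac{l-1}2$,
$\frac l2-1$ or $\frac l2-2$ according as $l$ is odd, $l\equiv0$ or $l\equiv 2\bmod 4$.
Since $g_s$ is rational, all its non-real eigenvalues have order $6$, and
$\theta=\frac16$. The eigenvalue $-1$ does not occur because $\frac n6+\frac12>1$.
Thus $\age(g)=\frac n6$ and $n\leqslant5$. We call this the {\it exceptional case}.
\smallskip

{\bf The order at a cusp.}
Suppose that $N\ne0$ and $\exp(jN)\in\Ot(L)$. We show that $G$ has order at least
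$y\psi(0)/(4\pi j)$. We may assume that $\kappa\in L$. The Gram determinant of the
positive definite form $P+xR=(1+x)R-(\cdot,\cdot)$ on $\ZZ\ell+\ZZ\kappa$ is
$$
\Delta=\frac{2(1+x)}{(Z,\overline Z)}
\left(\frac{2(1+x)\bigl(\Im(Z,\kappa)\bigr)^2}{(Z,\overline Z)}-(\kappa,\kappa)\right).
$$
By \eqref{asympt}, as $T\to\infty$ the quotient $\Delta^{-1/2}/T$ tends to
$$
\frac1{\sqrt{x(1+x)}}\quad\text{if }(\kappa,\kappa)>0,\qquad
\frac2{1+x}\quad\text{if }(\kappa,\kappa)=0 .
$$
The convergence is uniform for small $w$ and for $x$ in a compact subset of $(0,\infty)$.
In both cases the integral of the limit against $dx/(1+x)$ over $(0,\infty)$ is equal
to $2$. According to \eqref{gauss} we have $\Theta(x,Z)\geqslant y\psi(0)\Delta^{-1/2}$.
Restricting the integrals of Lemma \ref{lem-theta} to a large compact interval we get
$$
G\geqslant(2y\psi(0)-\varepsilon)\,T-C_\varepsilon .
$$
This proves the claim because $|q|^2=e^{-4\pi jT}$.
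\smallskip

{\bf The order along hyperplanes.}
Let $V\subset L\otimes\QQ$ be a subspace on which $N=0$ and $g_s=\epsilon=\pm1$. Suppose
that $\epsilon/\alpha=e^{2\pi ia}$ with $0<a<1$. We choose an eigenvector $\xi$ of $g_s$
with $(W_0,\xi)\ne0$. For $\lambda\in V$ the function $(\lambda,W)/(\xi,W)$ is multiplied
by $e^{2\pi ia}$ under $t\mapsto t+1$. Since $(\lambda,Z)=(\lambda,W)$, we obtain
$R_Z(\lambda)=O(|q|^{2a})$. Applying \eqref{E1} to finitely many terms of $G$ we see
that $G$ has order at least
\begin{equation}\label{hyper}
\frac a2\sum_{0\ne\lambda\in L^\vee\cap V}\mu(\lambda).
\end{equation}

{\bf The case $\theta=0$.}
If $g=1$, then $[Z]$ is a holomorphic map of the whole polydisc to $\cD(L)$, and
\eqref{goal} is clear. If $g_s=1$ and $N\ne0$, then $g$ is a transvection and
$g^c\in\Ot(L)$. By (ii) the order of $G$ is at least $1$.

Let $g_s$ be a reflection, so that $\age(g)=\frac12$. If $N\ne0$, then
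$\exp(2N)=g^2\in\Ot(L)$, and the order is at least $y\psi(0)/(8\pi)\geqslant\frac12$.
If $N=0$, then $g=\sigma_r$, where $r$ is orthogonal to the point $[W_0]\in\cD(L)$ and
hence has negative norm. We apply \eqref{hyper} with $V=\QQ r$ and $a=\frac12$.
By (iii) the order is at least $\frac12M(r)\geqslant\frac12$.
\smallskip

{\bf The exceptional case.}
The characteristic polynomial of $g$ is $(x-1)^\rho(x^2-x+1)^l$ with $l\geqslant1$ and
$k=\frac\rho2+l$. Its two factors generate the unit ideal of $\ZZ[x]$. Therefore we have
a corresponding orthogonal decomposition $L=L_1\oplus L_6$. The vector $\exp(tN)W_0$
belongs to $L_6\otimes\CC$. Hence $L_1$ is negative definite, and $N=0$ on $L_1$.

The operator $g-1$ is invertible on $L_6^\vee$, and $g^2$ acts trivially on $A$. Thus
$(g+1)L_6^\vee\subset L_6$. The determinant of $g+1$ on $L_6$ is $3^l$, so
$|\det L_6|\leqslant3^l$ and $|\det L_1|\geqslant 3^{-l}D$. By \eqref{gauss} and (iv)
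$$
\sum_{0\ne\lambda\in L_1^\vee}\mu(\lambda)\geqslant
bB\bigl(y^{-\rho/2}|\det L_1|^{1/2}-1\bigr)\geqslant
b\bigl((y/\sqrt3)^l-B\bigr)\geqslant12-2n .
$$
Now \eqref{hyper} with $V=L_1\otimes\QQ$ and $a=\frac16$ shows that $G$ has order at
least $1-\frac n6$. This proves \eqref{goal} in all cases.
\end{proof}

\section{Moduli spaces of OG6 and generalised Kummer type}

Let $\Lambda$ be the Beauville--Bogomolov lattice of a deformation type. We write
$\Orth^+(\Lambda)$ for the group of isometries preserving the orientation of positive
$3$-spaces, and $U$ for the hyperbolic plane. Let $h\in\Lambda$ be a primitive vector with
$(h,h)=2d>0$ and $(h,\Lambda)=\delta\ZZ$, and let $L=h^\perp$. By the Torelli theorem
(see \cite{V} and \cite[Theorem 1.10]{Mar1}) a component of the moduli space with this
polarisation is a Zariski open subset of the quotient of $\cD(L)$ by the stabiliser of $h$
in the monodromy group. This stabiliser has finite index in $\Orth^+(L)$. A finite cover
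of a variety of general type is of general type, so we may replace the stabiliser by a
larger group $\Gamma$.

The sublattice $L\oplus\ZZ h$ has index $2d/\delta$ in $\Lambda$. Therefore
$$
D=2d\,|\det\Lambda|/\delta^2 .
$$
Since $L$ is primitive, the orthogonal projection $\Lambda^\vee\to L^\vee$ is surjective.
As $\Lambda/L\cong\ZZ$, the group $A$ needs at most one generator more than
$\Lambda^\vee/\Lambda$. Moreover, if $g\in\Orth(\Lambda)$ fixes $h$, then
\begin{equation}\label{g-1}
(g-1)L^\vee=(g-1)\Lambda^\vee .
\end{equation}

For the type OG6 we have $\Lambda=3U\oplus2\latt{-2}$ (see \cite{Ra}). Thus $n=5$,
$\delta\in\{1,2\}$ and $D=8d/\delta^2$.

\begin{theorem}\label{thm-OG}
If $d\geqslant3200\,\delta^2$, then every component of the moduli space of manifolds of
type {\rm OG6} with a primitive polarisation of degree $2d$ and divisibility $\delta$ is
of general type.
\end{theorem}

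\begin{proof}
We have $D\geqslant160^2$. Let $\Gamma$ be the full stabiliser of $h$ in $\Orth^+(\Lambda)$.
\smallskip

{\bf The action on $A$.}
The non-zero classes of $\Lambda^\vee/\Lambda$ have norms $-\frac12$, $-\frac12$ and $-1$
modulo $2$. Let $\Lambda'$ be generated by $\Lambda$ and the last class. Any isometry
preserves $\Lambda'$ and acts trivially on $\Lambda^\vee/\Lambda'$. The subgroup
$C=(\Lambda'\cap h^\perp)/L$ of $A$ has order at most $2$, and it is fixed by $\Gamma$.
By \eqref{g-1} we have $(g-1)A\subset C$ for $g\in\Gamma$. Hence
$g^2-1=(g-1)^2+2(g-1)$ vanishes on $A$.
\smallskip

{\bf Transvections.}
An element of $-\Gamma$ acts as $-1$ on $A/C$. If it were a transvection, we would have
$8A\subset C$. This is impossible because $A$ has three generators and $D>2\cdot8^3$.
A transvection in $\Gamma$ acts on $\Lambda$ by the formula \eqref{transv}. The group
$\Lambda^\vee/\Lambda$ has no non-zero isotropic class, so there is $x\in\Lambda$ with
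$(x,\ell)=1$. It follows that $\kappa\in L+\QQ\ell$. Therefore $c=1$.
\smallskip

{\bf The choice of $y$ and $\psi$.}
We take $y=3.7$ and $\psi(0)=5.47$. We put $\psi=1.92$ on the non-zero element of $C$,
if there is one, and $\psi=0$ elsewhere. Then $\psi$ is admissible and invariant, and
$$
b\geqslant3.55,\qquad\hpsi(0)\leqslant7.39,\qquad 97.4<y^{7/2}<97.5,\qquad B<0.61 .
$$
The conditions (i), (ii) and (iv) follow from
$$
5.47+0.61\cdot7.39<10,\qquad 3.7\cdot5.47>4\pi,\qquad 3.55\,(2.13-0.61)>2 .
$$

{\bf Reflections.}
If $\sigma_r\in\Gamma$, then by Lemma \ref{lem-mirror} we have $p\leqslant2$ and the class
of $r/p$ lies in $C$. For $p=1$ and $p=2$ respectively we get
$$
M(r)\geqslant5.47\,e^{-2\pi/y}>1.001,\qquad
M(r)\geqslant1.92\,e^{-\pi/y}+5.47\,e^{-4\pi/y}>1.004 .
$$
If $\sigma_r\in-\Gamma$, then $\sigma_r-1$ acts on $A/C$ as $-2$. Hence
$p\geqslant\frac12|2A|\geqslant D/16$, and Lemma \ref{lem-mirror} gives
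$$
M(r)\geqslant\frac b2\Bigl(\frac{y^{7/2}}{\sqrt{32y}}-B\Bigr)>14 .
$$
Thus (iii) holds, and we can apply Theorem \ref{thm-crit}.
\end{proof}

For generalised Kummer varieties of dimension $2m\geqslant4$ we have
$\Lambda=3U\oplus\latt{-2m-2}$ (see \cite{Be}). Thus $n=4$ and $D=4d(m+1)/\delta^2$.
According to Markman \cite{Mar2} and Mongardi \cite{Mo}, the monodromy group consists of
those $g\in\Orth^+(\Lambda)$ which act on $\Lambda^\vee/\Lambda$ as the multiplication
by $\det g$.

\begin{theorem}\label{thm-Kum}
Every component of the moduli space of manifolds of generalised Kummer type of dimension
$2m\geqslant4$ with a primitive polarisation of degree $2d$ and divisibility $\delta$ is of
general type in the following cases:

{\bf 1.} $\delta\geqslant3$ and $d(m+1)\geqslant175\,\delta^2$;

{\bf 2.} $\delta\leqslant2$ and $d(m+1)\geqslant10^5\,\delta^2$.
\end{theorem}

\begin{proof}
Let $\Gamma$ be the stabiliser of $h$ in the monodromy group. By \eqref{g-1} its elements
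of determinant $1$ belong to $\Ot(L)$. In particular this is true for all squares.

{\bf 1.} The class of $h/\delta$ in $\Lambda^\vee/\Lambda$ has order $\delta\geqslant3$ and is
fixed by $\Gamma$. Hence all elements of $\Gamma$ have determinant $1$. The rank of $L$ is
even, so $\pm\Gamma$ contains no reflections. A transvection in $-\Gamma$ would give $8A=0$.
This is impossible because $A$ has two generators and $D\geqslant700$. Thus $c=1$.

We take $y=2.4$, $\psi(0)=5.24$ and $\psi=0$ elsewhere. Then $\hpsi=5.24$ and $B<0.523$.
The conditions (i), (ii) and (iv) follow from
$$
5.24\cdot1.523<8,\qquad 2.4\cdot5.24>4\pi,\qquad 5.24\,(1.385-0.523)>4 .
$$

{\bf 2.} If all elements of $\Gamma$ have determinant $1$, the previous argument applies.
Otherwise all elements of determinant $-1$ induce the same involution $\iota$ of $A$. The
subgroups $C_\pm=(\iota\pm1)A$ are $\Gamma$-invariant. Their sum contains $2A$, so
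$$
|C_+|\cdot|C_-|\geqslant D/4 .
$$
For a reflection $\sigma_r\in\pm\Gamma$ the group $(\sigma_r-1)A$ of order $p$ is equal to
$C_+$ or to $C_-$. Let $C$ be the one of smaller order, $p_0=|C|$ and $Y=D^{1/6}$. We have
$D\geqslant4\cdot10^5$, so $Y>8.58$. We check the conditions of Theorem \ref{thm-crit}
with $c=2$, which is sufficient for both values of $c$.

Let $p_0\geqslant5Y$. We take $y=Y$, $\psi(0)=3.9$ and $\psi=0$ elsewhere. Then $B=1$, and
(i), (ii) and (iv) are immediate. For any reflection in $\pm\Gamma$
$$
M(r)\geqslant\mu(r/p)\geqslant3.9\,e^{-2\pi Y/p}\geqslant3.9\,e^{-2\pi/5}>1 .
$$

Let $p_0<5Y$. We take $y=Y/2$, so that $B=\frac18$. We put $\beta=\min(2,10/p_0)$,
$\psi(0)=5.9$, $\psi=\beta$ on $C\setminus\{0\}$ and $\psi=0$ elsewhere. The function
$\hpsi$ takes only the values $5.9-\beta$ and $5.9-\beta+\beta p_0$. Hence $\psi$ is
admissible, $b\geqslant3.9$ and $\hpsi(0)\leqslant15.9$. The conditions (i), (ii) and (iv)
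follow from
$$
5.9+\tfrac18\cdot15.9<8,\qquad 4.29\cdot5.9>8\pi,\qquad 3.9\,(2.47-0.125)>4 .
$$
For (iii) we use Lemma \ref{lem-mirror}. Suppose that $(\sigma_r-1)A=C$. If $p=1$, then
$M(r)\geqslant\frac{5.9}2\bigl(\frac12\sqrt Y-1\bigr)>1$. If $2\leqslant p\leqslant5$, then
$\beta=2$ and $M(r)\geqslant\frac12\sqrt{Yp}-1>1$. If $5<p<5Y$, then
$$
M(r)\geqslant\frac5p\Bigl(\frac{\sqrt{Yp}}2-1\Bigr)\geqslant\frac{\sqrt5}2-\frac1Y>1,
$$
since the middle expression decreases in $p$ when $Yp>16$. Finally, if $(\sigma_r-1)A$ is
the other subgroup, then $p\geqslant D/(4p_0)>Y^5/20$ and
$$
M(r)\geqslant\frac{3.9}{16}\Bigl(\frac{Y^2}{\sqrt{20}}-1\Bigr)>3 .
$$
Thus Theorem \ref{thm-crit} applies in all cases.
\end{proof}

\end{document}
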